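# Subquadratic algorithms for radial basis function kernel matrices in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The numerical rank of a radial basis function (RBF) kernel matters because a low rank lets one compute with an $n\times n$ kernel matrix $K$ in fewer than $n^2$ operations. In high dimensions the rank needed can be of order $n$, even for the Gaussian kernel on the unit sphere. We prove that subquadratic computation remains possible, for every point set and every bandwidth. There are three results.

- A short signed sum of entrywise products of rank-$m$ kernels approximates the Gaussian kernel at the rate $1/m$. Rank $m$ alone gives $1/\sqrt m$.
- In dimension $d$, all entries of $K\mathbf w$ can be computed to error $\epsilon\|\mathbf w\|_1$ in $\tilde O(nd\,\epsilon^{-0.814})$ operations. The best previous exponent for general $d$ was $1$. In particular, Euclidean error $\epsilon\|\mathbf w\|_2$ costs $\tilde O(dn^{1.814})$ operations for fixed $\epsilon$.
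- For fixed accuracy, fixed regularization and $d=n^{o(1)}$, kernel ridge regression costs $O(n^{1.814})$ operations, whatever its effective dimension.

The algorithms are randomized and use fast matrix multiplication. They cover the Gaussian, Laplace, Matérn, Cauchy and inverse multiquadric kernels.

## 1 Introduction

Let $K_{ij}=f(\|\mathbf x_i-\mathbf y_j\|_2^2)$ be an RBF kernel matrix on $n$ targets and $n$ sources in $\mathbb R^d$. Density estimation requires products with $K$. Kernel ridge regression and Gaussian process regression require linear solves with $K+\lambda I$. Merely writing $K$ down takes $n^2$ steps.

The standard remedy is a low-rank approximation. Wang, Li and Darve [1] asked why this works in high dimensions. They bounded the *function rank*, the number of terms $g(\mathbf x)h(\mathbf y)$ needed to approximate the kernel. For a fixed accuracy and a fixed diameter, their bound is polynomial in $d$.

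In linear algebra, however, the entrywise accuracy cannot stay fixed as $n$ grows. An error of $1/n$ in each entry can already change $K\mathbf w$ by $\|\mathbf w\|_2$. At this accuracy, low-rank structure can disappear. There are points on the unit sphere in dimension about $n^{0.1}$ whose Gaussian kernel matrix has all its entries and all its eigenvalues bounded below by a positive constant (Section 4). Such a matrix is neither nearly sparse nor nearly of low rank.

This paper addresses the computational question behind the study of rank. Can every high-dimensional RBF kernel matrix be applied, and its regularized system solved, in truly subquadratic time? We show that it can, at the accuracy just described and at a polynomially finer one.

### 1.1 Related Work

One line of work bounds the rank. Besides the polynomial expansions of [1], random Fourier features [2] and random embeddings [3] give entrywise error $\epsilon$ with rank $\tilde O(\epsilon^{-2})$. Faster feature maps and a nearly matching lower bound appear in [4].

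A second line concerns kernel sums with error $\epsilon\|\mathbf w\|_1$. The fast Gauss transform [5] has a cost exponential in $d$. The polynomial method [6] takes almost linear time when $d=O(\log n)$ and the squared diameter is $o(\log n)$. For general dimension and bandwidth, the best bound we know is $n/\epsilon$, up to factors depending on $d$ and logarithms. It comes from the coresets of Phillips and Tai [7], and it becomes quadratic at $\epsilon=1/n$.

Alman and Guan [8] proved conditional hardness at error $n^{-C}$ for large $C$. They raised the question of whether the coreset bound is optimal. Theorem 2.2 shows that it is not, for the kernels considered here. Chen et al. [9] combine polynomial features with a coreset to reduce the *space* below $1/\epsilon$, for small radius and polylogarithmic dimension.

A third line concerns matrix-vector products in the Euclidean norm. Hashing gives subquadratic algorithms with relative error for nonnegative vectors [10, 11]. For signed vectors, Indyk, Kapralov, Sheth and Wagner [12] obtain error $\epsilon\|\mathbf w\|_2$ for the Gaussian kernel in time $\tilde O(dn^{1.89}/\epsilon^2)$. They need a sparsity assumption under which the entries of $K$ sum to $O(n)$. This is the closest earlier result. We remove the assumption and lower the exponent.

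For ridge regression, the known worst-case bounds [13, 14, 15] are at least $n$ times the effective dimension $\operatorname{tr}K(K+\lambda I)^{-1}$. This product can be of order $n^2$. It is also a lower bound for algorithms that only query the entries of a general kernel matrix [16].

Our proofs borrow several ideas.

- The cancellation in (2.2) has the form of the Richardson error reduction used for weighted pseudorandom generators [17, 18].
- Matrix multiplication was used to aggregate tensor-product features by Karppa, Kaski and Kohonen [19].
- Treating a main term by features and the remainder by a subsample is a control-variate argument, related to [9].
- The preconditioner is the one analyzed in [13].

The new step is to make random Fourier features compatible with fast matrix multiplication at a controlled cost in variance, uniformly in the bandwidth.

### 1.2 Main Results

The Gaussian kernel is a product over coordinates. Cut the coordinates into a prefix and a suffix, and approximate each of the two factors with $m$ random Fourier features. The product of these approximations has $m^2$ features, and fast matrix multiplication applies it in far fewer than $m^2$ operations per point. Its error, however, is still of order $m^{-1/2}$.

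Our first result is that a signed sum over all positions of the cut cancels this error exactly. The $m^2$ resulting estimators are uncorrelated, and the error drops to order $1/m$.

Our second result combines this representation with a random sample of the sources. The two errors multiply, while the two costs add. The total cost is $\tilde O(nd\,\epsilon^{-0.814})$. For $d=n^{o(1)}$, this is truly subquadratic down to $\epsilon=n^{-1.22}$.

Our third result solves $(K+\lambda I)\mathbf a=\mathbf b$. For $d=n^{o(1)}$ and fixed $\lambda$, the cost is that of one product, up to a factor $n^{o(1)}$. To our knowledge, this is the first truly subquadratic worst-case algorithm for kernel ridge regression in high dimensions.

### 1.3 Organization

Section 2 states the theorems and Section 3 proves them. Section 4 shows that low-rank matrices and subsets of the sources cannot give these guarantees, and that the rate of the representation is optimal. Section 5 concludes.

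## 2 Main theorems

The first theorem describes the representation. The other results concern products and linear solves.

**Notations.** We write $\circ$ for the entrywise product, $\imath=\sqrt{-1}$, and $\|\mathbf a\|_A^2=\mathbf a^TA\mathbf a$. The Gaussian kernel is $\mathcal G(\mathbf x,\mathbf y)=e^{-\|\mathbf x-\mathbf y\|_2^2}$. Throughout, $n\ge2$ and $0<\epsilon\le 1/2$. The notation $\tilde O$ hides factors polylogarithmic in the parameters, and constants that depend on $f$ and on the matrix multiplication algorithm.

The points are arbitrary. A bandwidth can therefore be absorbed into them, and no bound depends on it.

**Kernel Assumption.** There is a probability measure $\nu$ on $(0,\infty)$ and a number $\alpha>0$ such that
$$f(z)=\int e^{-\tau z}\,d\nu(\tau),\qquad \int(\tau^\alpha+\tau^{-\alpha})\,d\nu(\tau)<\infty .$$

By Schoenberg's theorem [20], every continuous RBF that is positive definite in all dimensions has such an integral form, up to scaling and an additive constant. The moment condition holds when $\nu$ is a point mass (Gaussian), a gamma law (Cauchy, inverse multiquadric), or an inverse gamma law (Laplace, Matérn).

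**Computation Assumption.** Real arithmetic, comparisons, rounding, elementary functions, evaluations of $f$, and uniform or normal random draws have unit cost. The quadrature nodes and weights of Lemma 3.2 are available; they depend only on $f$ and a tolerance. Two complex $m\times m$ matrices can be multiplied in $O(m^\omega)$ operations, where $2\le\omega\le2.4$.

Both assumptions are in force below. Define
$$\beta=\frac{2(\omega-1)}{\omega+1},\qquad \gamma=\frac{2}{5-\omega}. \tag{2.1}$$
Then $2/3\le\gamma\le\beta<1$. The value $\omega=2.372$ is admissible [21], and it gives $\beta<0.814$ and $\gamma<0.762$. The recently announced exponent $9/4$ [22] would bring $\beta$ arbitrarily close to $10/13$. We do not rely on it.

To define the representation, draw $\xi^1,\dots,\xi^m,\zeta^1,\dots,\zeta^m$ independently from $N(0,2I_d)$. For $0\le k\le d$, set
$$L_k(\mathbf x,\mathbf y)=\frac1m\sum_{a=1}^m e^{\imath\sum_{l\le k}\xi^a_l(x_l-y_l)},\qquad 
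R_k(\mathbf x,\mathbf y)=\frac1m\sum_{b=1}^m e^{\imath\sum_{l>k}\zeta^b_l(x_l-y_l)} .$$
Each of these has function rank at most $m$ over $\mathbb C$. With $g_k(\mathbf x,\mathbf y)=e^{-(x_k-y_k)^2}$, let
$$\mathcal H=\operatorname{Re}\Big[\sum_{k=1}^{d}L_{k-1}\,g_k\,R_k-\sum_{k=1}^{d-1}L_kR_k\Big]. \tag{2.2}$$

**Theorem 2.1.** *The random kernel $\mathcal H$ satisfies $\mathbf E\,\mathcal H=\mathcal G$ and has the following properties.*

*(a) For all $\mathbf x,\mathbf y$,*
$$\mathbf E\,|(\mathcal H-\mathcal G)(\mathbf x,\mathbf y)|^2\le\frac{2+4\|\mathbf x-\mathbf y\|_2^2}{m^2}.$$

*(b) For all $\mathbf x,\mathbf y_1,\dots,\mathbf y_n$ and $\mathbf w\in\mathbb R^n$,*
$$\mathbf E\Big|\sum_jw_j(\mathcal H-\mathcal G)(\mathbf x,\mathbf y_j)\Big|^2\le\frac{4d}{m^2}\sum_{j,j'}w_jw_{j'}\,\mathcal G(\mathbf y_j,\mathbf y_{j'}).$$

*(c) For any $n$ targets and $n$ sources, with probability at least $1-1/n$,*
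$$\max_{i,j}|(\mathcal H-\mathcal G)(\mathbf x_i,\mathbf y_j)|\le\frac{57\sqrt d\,(\ln n)^{3/2}}{m}.$$

*(d) For $0<\eta<1/2$ there is a kernel $\mathcal H_\eta$ with $|\mathcal H_\eta-\mathcal H|\le d\eta$ everywhere. Its matrix on any $n_1$ targets and $n_2$ sources can be applied to a vector in $\tilde O((n_1+n_2)\,d\,m^{\omega-1})$ operations.*

The proof is in Section 3.1. Part (a) is used for kernel sums. Part (b) controls the error by the energy of $\mathbf w$, which is what an iterative solver needs.

**Theorem 2.2.** *Given $n$ targets, $n$ sources and $\mathbf w\in\mathbb R^n$, a randomized algorithm computes in*
$$\tilde O\big(nd\,\epsilon^{-\beta}\big)$$
*operations a vector $\mathbf v$ such that*
$$\mathbf E\,|v_i-(K\mathbf w)_i|^2\le\epsilon^2\|\mathbf w\|_1^2\qquad\text{for every } i. \tag{2.3}$$
*For every $0<\delta\le1$, the same guarantee is also attainable in $\tilde O(nd\,\epsilon^{-2/3-\delta}+d\,\epsilon^{-C})$ operations. Here $C$ and the implied constant depend on $\delta$.*

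**Remark.** The second bound shows that the exponent approaches $2/3$ when $n$ is large compared with $1/\epsilon$. It needs no conjecture about $\omega$.

**Corollary 2.3.** *With probability at least $1-1/n$, one can compute a vector $\mathbf v$ with*

*(a) $\|\mathbf v-K\mathbf w\|_\infty\le\epsilon\|\mathbf w\|_1$, in $\tilde O(nd\,\epsilon^{-\beta})$ operations;*

*(b) $\|\mathbf v-K\mathbf w\|_p\le\epsilon\|\mathbf w\|_p$ for all $1\le p\le\infty$, in $\tilde O(dn^{1+\beta}\epsilon^{-\beta})$ operations.*

The proofs of Theorem 2.2 and Corollary 2.3 are in Sections 3.2 and 3.3. The error in (b) carries no factor of $\|K\|_2$, which can be as large as $n$.

We now let the targets and sources coincide, so that $K$ is positive semidefinite.

**Theorem 2.4.** *Let $0<\lambda\le n$, $A=K+\lambda I$ and $\mathbf b\in\mathbb R^n$. A randomized algorithm computes in*
$$\tilde O\Big(nd\Big[\Big(\frac{nd}{\lambda}\Big)^{\gamma}+\Big(\frac{n}{\lambda\epsilon}\Big)^{\beta}\Big]\Big)$$
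*operations a vector $\hat{\mathbf a}$ such that, with probability at least $9/10$,*
$$\|A\hat{\mathbf a}-\mathbf b\|_2^2\le\epsilon^2\lambda\,\mathbf b^TA^{-1}\mathbf b\le\epsilon^2\|\mathbf b\|_2^2 . \tag{2.4}$$
*On this event, the ridge objective $J(\mathbf a)=\|K\mathbf a-\mathbf b\|_2^2+\lambda\mathbf a^TK\mathbf a$ satisfies $J(\hat{\mathbf a})\le(1+\epsilon^2)\min J$.*

The proof is in Section 3.4.

**Remark.** In Gaussian process regression, $\lambda$ is the noise variance, and it is typically independent of $n$. For $d=n^{o(1)}$, the bound is truly subquadratic whenever $\lambda\epsilon\ge n^{-0.22}$.

Table 1 compares the results with earlier worst-case bounds.

**Table 1.** Theorem summary for $d=n^{o(1)}$, omitting factors $n^{o(1)}$.

| Task | Earlier bound | This paper | If $\omega=2$ |
|---|---|---|---|
| $K\mathbf w$, entrywise error $\epsilon\lVert\mathbf w\rVert_1$ | $n/\epsilon$ | $n/\epsilon^{0.814}$ | $n/\epsilon^{2/3}$ |
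| $K\mathbf w$, Euclidean error $\epsilon\lVert\mathbf w\rVert_2$, fixed $\epsilon$ | $n^2$, or $n^{1.89}$ assuming sparsity | $n^{1.814}$ | $n^{5/3}$ |
| Ridge regression, fixed $\lambda$ and $\epsilon$ | $n^2$ or more | $n^{1.814}$ | $n^{5/3}$ |

## 3 Theorem Proofs

The proofs use three published results.

- **Moment inequality** [23]. If $X_k$ are real martingale differences and $p\ge2$, then $\|\sum_kX_k\|_{L^p}^2\le(p-1)\sum_k\|X_k\|_{L^p}^2$.
- **Rectangular multiplication** [24]. For each $\delta>0$ there is an integer $c$ such that an $m^c\times m$ matrix and an $m\times m$ matrix can be multiplied in $O(m^{c+1+\delta})$ operations.
- **Matrix Chernoff bound** [25]. Let $X_1,\dots,X_s$ be independent positive semidefinite $n\times n$ matrices with mean $I$ and norm at most $B$. Their average has its spectrum in $[1/2,3/2]$ with probability at least $1-2ne^{-s/(10B)}$.

### 3.1 Proof of Theorem 2.1

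We begin with the cost of one entrywise product.

**Lemma 3.1.** *Let $L=UV^T$ and $R=U'V'^T$ be $n_1\times n_2$ matrices, given by factors with $m$ columns. Then $(L\circ R)\mathbf w$ can be computed in $O((n_1+n_2)m^{\omega-1})$ operations.*

*Proof.* Put $W=V^T\operatorname{diag}(\mathbf w)V'$. Then
$$((L\circ R)\mathbf w)_i=\sum_{b=1}^m(UW)_{ib}\,U'_{ib}. \tag{3.1}$$
If $n_1,n_2\ge m$, computing $W$ and $UW$ takes $O((n_1+n_2)/m)$ products of $m\times m$ matrices, and the bound follows.

Otherwise let $k=\min(n_1,n_2)<m$. Form $L$ and $R$ explicitly, using $O((n_1+n_2)m/k^2)$ products of $k\times k$ matrices. This costs $O((n_1+n_2)mk^{\omega-2})$ operations, which is within the bound. ∎

*Proof of Theorem 2.1.*

*Exact cancellation.* Fix $\mathbf x,\mathbf y$ and write $\mathbf u=\mathbf x-\mathbf y$. For one independent pair $\xi,\zeta\sim N(0,2I_d)$, set
$$\phi_k=\prod_{l\le k}e^{\imath\xi_lu_l},\qquad \psi_k=\prod_{l>k}e^{\imath\zeta_lu_l},\qquad D_k=\phi_{k-1}\big(g_k-e^{\imath\xi_ku_k}\big)\psi_k .$$
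Define
$$h(\xi,\zeta)=\phi_d+\sum_{k=1}^dD_k=\sum_{k=1}^d\phi_{k-1}g_k\psi_k-\sum_{k=1}^{d-1}\phi_k\psi_k .$$
Expanding the products in (2.2) gives
$$\mathcal H(\mathbf x,\mathbf y)=\operatorname{Re}\frac1{m^2}\sum_{a,b}h(\xi^a,\zeta^b).$$

We have $\mathbf Ee^{\imath\xi_ku_k}=\mathbf Ee^{\imath\zeta_ku_k}=g_k$. Hence the $D_k$ are martingale differences for the filtration $\mathcal F_k=\sigma(\zeta,\xi_1,\dots,\xi_k)$. It follows that $\mathbf E[h\mid\zeta]=\mathbf E\phi_d=\mathcal G$.

Averaging over $\zeta$ instead gives
$$\mathbf E[D_k\mid\xi]=\phi_{k-1}\,g_k\cdots g_d-\phi_k\,g_{k+1}\cdots g_d .$$
These terms telescope to $\mathcal G-\phi_d$. Therefore
$$\mathbf E[h\mid\xi]=\mathbf E[h\mid\zeta]=\mathcal G(\mathbf x,\mathbf y). \tag{3.2}$$
In particular, $\mathbf E\,\mathcal H=\mathcal G$.

*Variance.* Let a superscript $\mathbf w$ denote the sum of a quantity over $\mathbf y=\mathbf y_j$ with weights $w_j$. By linearity, (3.2) also holds for $h^{\mathbf w}$ and $\mathcal G^{\mathbf w}$.

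The $m^2$ variables $h^{\mathbf w}(\xi^a,\zeta^b)-\mathcal G^{\mathbf w}$ are pairwise orthogonal. Indeed, of two distinct such variables, the first involves a frequency vector that the second does not. Averaging over that vector gives zero by (3.2). The $D_k^{\mathbf w}$ are also orthogonal, being martingale differences. Thus
$$\mathbf E|\mathcal H^{\mathbf w}-\mathcal G^{\mathbf w}|^2\le\frac{\mathbf E|h^{\mathbf w}|^2}{m^2}\le\frac2{m^2}\Big(\mathbf E|\phi_d^{\mathbf w}|^2+\sum_{k=1}^d\mathbf E|D_k^{\mathbf w}|^2\Big). \tag{3.3}$$

For one source of weight $1$, we have $|\phi_d|=1$ and $\mathbf E|D_k|^2=1-g_k^2\le2u_k^2$. This proves (a).

For general weights, let $Y_k=(\phi_k\psi_k)^{\mathbf w}$. The vector $(\xi_1,\dots,\xi_k,\zeta_{k+1},\dots,\zeta_d)$ has law $N(0,2I_d)$, so
$$\mathbf E|Y_k|^2=\sum_{j,j'}w_jw_{j'}\mathcal G(\mathbf y_j,\mathbf y_{j'}).$$
Moreover, $\phi_d^{\mathbf w}=Y_d$ and $D_k^{\mathbf w}=\mathbf E[Y_k\mid\mathcal F_{k-1}]-Y_k$. Each of the $d+1$ expectations on the right of (3.3) is therefore at most this quadratic form. Since $2(d+1)\le4d$, part (b) follows.

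*Maximum error.* Since $|D_k|\le2$, the moment inequality gives
$$\|\operatorname{Re}h-\mathcal G\|_{L^p}\le2+2\sqrt{pd}\le4\sqrt{pd}.$$
Apply the inequality next to the sum over $b$ for fixed $a$, and then to the sum over $a$. By (3.2), both are sums of martingale differences. We obtain
$$\|(\mathcal H-\mathcal G)(\mathbf x,\mathbf y)\|_{L^p}\le 4p^{3/2}\sqrt d/m .$$
Take $p=3\ln n$. By Markov's inequality, an entry exceeds $e$ times this bound with probability at most $n^{-3}$. A union bound and $4e\cdot3^{3/2}<57$ give (c).

*Separating the univariate factor.* Write real numbers $s,t$ as $s=\lfloor s\rfloor+s'$ and $t=\lfloor t\rfloor+t'$. With $c=\lfloor s\rfloor-\lfloor t\rfloor$,
$$e^{-(s-t)^2}=e^{-(c+s')^2}\,e^{2ct'-t'^2}\,e^{2s't'} .$$
Let $\Lambda=\lceil\sqrt{\ln(1/\eta)}\rceil$. If $|c|>\Lambda$, replace this value by zero, with error at most $\eta$. Otherwise, replace $e^{2s't'}$ by its first $p_0$ Taylor terms. The relative error is at most $2^{p_0}/p_0!$, which is at most $\eta$ for some $p_0=O(\log(1/\eta))$.

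Define $\mathcal H_\eta$ by making this replacement in every $g_k$ in (2.2). Since $|L_k|,|R_k|\le1$, we have $|\mathcal H_\eta-\mathcal H|\le d\eta$.

*Operation count.* Running sums over the coordinates give the factors of all the $L_k$ and $R_k$ in $O((n_1+n_2)md)$ operations. Lemma 3.1 applies directly to each term $L_kR_k$.

For a term containing $g_k$, sort the points into cells by the integer part of their $k$-th coordinate. Each pair of nonempty cells with $|c|\le\Lambda$ contributes one block per Taylor term. This block is a submatrix of $L_{k-1}\circ R_k$ with its rows and columns rescaled, so Lemma 3.1 applies to it. Each point lies in at most $(2\Lambda+1)p_0$ blocks. Summing over the blocks and over $k$ proves (d). ∎

### 3.2 Proof of Theorem 2.2

We first reduce a general kernel to a few Gaussians. Approximations of this kind are classical; see [26].

**Lemma 3.2.** *For $0<\eta<1/2$ there are $O(\log^2(1/\eta))$ nodes $\tau_\ell>0$ and weights $c_\ell\ge0$ with $\sum_\ell c_\ell\le1$ and*
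$$\Big|f(z)-\sum_\ell c_\ell e^{-\tau_\ell z}\Big|\le\eta\qquad\text{for all } z\ge0 .$$

*Proof.* By the moment condition, all but $\eta/2$ of the mass of $\nu$ lies in $O(\log(1/\eta))$ dyadic intervals. Such an interval has a midpoint $\tau_0$ and half-length $\tau_0/3$.

The function $\tau\mapsto e^{-\tau z}$ is bounded by $1$ on the complex disc $|\tau-\tau_0|\le\tau_0$. By Cauchy's estimate, its Taylor polynomial of degree $2p-1$ has error at most $\frac32\,9^{-p}$ on the interval, uniformly in $z$.

Replace the restriction of $\nu$ to the interval by its Gauss rule with at most $p$ nodes. This rule has positive weights and is exact to degree $2p-1$. Its error is thus at most $3\cdot9^{-p}$ times the mass of the interval. Taking $p=O(\log(1/\eta))$ completes the proof. ∎

*Proof of Theorem 2.2.* We first make the variance independent of the dimension and the distance, and then sample the sources. Let $m\ge3$.

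*Removing distant pairs.* Let $\Pi$ be a $2\times d$ matrix of independent standard normal variables, independent of $\mathcal H$. Tile the plane by squares of side $\ln m$. Put $B(\mathbf x,\mathbf y)=1$ if $\Pi\mathbf x$ and $\Pi\mathbf y$ lie in equal or touching squares, and $B(\mathbf x,\mathbf y)=0$ otherwise.

Let $z=\|\mathbf x-\mathbf y\|_2^2>0$. Then $\Pr(\|\Pi(\mathbf x-\mathbf y)\|_2^2>t)=e^{-t/(2z)}$. The squared projected distance is at least $\ln^2m$ when $B=0$, and at most $8\ln^2m$ when $B=1$. Hence
$$\Pr(B=0)\le e^{-\ln^2m/(2z)},\qquad \Pr(B=1)\le\min\{1,\,4\ln^2m/z\}.$$
Theorem 2.1(a) now gives
$$\mathbf E|B\mathcal H-\mathcal G|^2\le\frac{2+16\ln^2m}{m^2}+e^{-2z-\ln^2m/(2z)}\le\frac{19\ln^2m}{m^2},$$
where we used $2z+\ln^2m/(2z)\ge2\ln m$. The bound also holds for $z=0$, where $B=1$.

Take $\eta=1/(dm)$ in Theorem 2.1(d) and Lemma 3.2, and define
$$F_{ij}=\sum_\ell c_\ell\,(B\mathcal H_\eta)(\sqrt{\tau_\ell}\,\mathbf x_i,\sqrt{\tau_\ell}\,\mathbf y_j).$$
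By the triangle inequality in $L^2$, the matrix $E=F-K$ satisfies
$$(\mathbf E\,E_{ij}^2)^{1/2}\le\frac{\sqrt{19}\ln m+2}{m}\le\frac{7\ln m}{m}. \tag{3.4}$$
For each $\ell$, a point lies in at most nine pairs of equal or touching squares. Applying Theorem 2.1(d) to each nonempty pair, we can multiply by $F$ in $\tilde O(ndm^{\omega-1})$ operations.

*Sampling the sources.* Assume $\mathbf w\ne0$. Independently of $F$, draw $r$ independent indices $j_1,\dots,j_r$ with probabilities $|w_j|/\|\mathbf w\|_1$. With $\mathbf e_j$ the coordinate vectors, set
$$\mathbf w'=\frac{\|\mathbf w\|_1}{r}\sum_{k=1}^r\operatorname{sign}(w_{j_k})\,\mathbf e_{j_k},\qquad 
\mathbf v=K\mathbf w'+F(\mathbf w-\mathbf w').$$
The product $K\mathbf w'$ is computed directly, in $O(ndr)$ operations.

*Error analysis.* We have $\mathbf v-K\mathbf w=E(\mathbf w-\mathbf w')$. Given $E$, the number $(E\mathbf w')_i$ is an average of $r$ independent variables with mean $(E\mathbf w)_i$. Each of them has second moment $\|\mathbf w\|_1\sum_j|w_j|E_{ij}^2$. By (3.4),
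$$\mathbf E|v_i-(K\mathbf w)_i|^2\le\frac{49\ln^2m}{r\,m^2}\,\|\mathbf w\|_1^2. \tag{3.5}$$
Choose $r=\lceil m^{\omega-1}\rceil$. Then (2.3) holds for some $m=\tilde O(\epsilon^{-2/(\omega+1)})$. The total cost is $\tilde O(ndm^{\omega-1})=\tilde O(nd\,\epsilon^{-\beta})$.

*The second bound.* First replace $\mathbf w$ by a sample of the same kind, of size $n_0=\lceil4/\epsilon^2\rceil$. This does not increase the $\ell_1$ norm. Since $|K_{ij}|\le1$, it changes each output by at most $\epsilon\|\mathbf w\|_1/2$ in root mean square.

Run the algorithm on the remaining sources with $r=m$. By (3.5), accuracy $\epsilon/2$ needs only $m=\tilde O(\epsilon^{-2/3})$.

Every point lies in $\tilde O(d)$ blocks, and every block contains a source. So there are $\tilde O(dn_0)$ blocks. Evaluate an $n_1\times n_2$ block by (3.1), forming $W$ directly and $UW$ by rectangular multiplication. This takes
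$$O\big(n_2m^2+n_1m^{1+\delta}+m^{c+1+\delta}\big)$$
operations. The sum over the blocks is $\tilde O(ndm^{1+\delta}+dn_0m^{c+2})$, which gives the stated bound. ∎

### 3.3 Proof of Corollary 2.3

Run Theorem 2.2 with accuracy $\epsilon/2$. By Markov's inequality, each coordinate has error at most $\epsilon\|\mathbf w\|_1$ with probability at least $3/4$. The coordinatewise median of $O(\log n)$ independent runs gives (a).

For (b), apply (a) with accuracy $\epsilon/n$. Hölder's inequality then gives
$$\|\mathbf v-K\mathbf w\|_p\le\epsilon\, n^{1/p-1}\|\mathbf w\|_1\le\epsilon\|\mathbf w\|_p .\qquad∎$$

### 3.4 Proof of Theorem 2.4

Put $N=nd/\lambda\ge1$. We first build a solver of constant accuracy, and then refine its output with Theorem 2.2.

**Lemma 3.3.** *There is a randomized setup that costs $\tilde O(ndN^\gamma)$ operations and succeeds with probability at least $19/20$. After a successful setup, for any $\mathbf r\in\mathbb R^n$ one can compute in $\tilde O(ndN^\gamma)$ operations a random vector $\mathbf a$ with*
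$$\big(\mathbf E\|\mathbf a-A^{-1}\mathbf r\|_A^2\big)^{1/2}\le\tfrac14\|\mathbf r\|_{A^{-1}} .$$

*Proof.* Take $\eta=1/(2700N)$, and let $K'$ be the kernel matrix of the exponential sum in Lemma 3.2. Then $K'$ is positive semidefinite and $\|K'-K\|_2\le n\eta\le\lambda/2$.

*Preconditioner.* Set
$$\mu=\max\{\lambda,\,nN^{1-2\gamma}\},\qquad\kappa=9\mu/\lambda,\qquad s=\lceil30(n/\mu)\ln(40n)\rceil .$$
Then $\lambda\le\mu\le n$, $\kappa\le9N^{2-2\gamma}$ and $s=\tilde O(N^{2\gamma-1})$.

Define a random vector $\mathbf z\in\mathbb R^n$ as follows. With probability $c_\ell$, let
$$z_i=\sqrt2\cos(\sqrt{\tau_\ell}\,\xi^T\mathbf x_i+\varphi),$$
where $\xi\sim N(0,2I_d)$ and $\varphi$ is uniform on $[0,2\pi)$. With the remaining probability, let $\mathbf z=0$. Then $\mathbf E\,\mathbf z\mathbf z^T=K'$ and $\|\mathbf z\|_2^2\le2n$.

Let the columns of $Z$ be $s$ independent copies of $\mathbf z/\sqrt s$, and put $P=3(ZZ^T+\mu I)$. The matrix
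$$(K'+\mu I)^{-1/2}(\mathbf z\mathbf z^T+\mu I)(K'+\mu I)^{-1/2}$$
has mean $I$ and norm at most $3n/\mu$. By the matrix Chernoff bound, with probability at least $19/20$,
$$\tfrac32(K'+\mu I)\preceq P\preceq\tfrac92(K'+\mu I).$$
We fix such a $P$. Since
$$\tfrac{\lambda}{2\mu}(K'+\mu I)\preceq A\preceq\tfrac32(K'+\mu I),$$
the spectrum of $M=P^{-1/2}AP^{-1/2}$ lies in $[1/\kappa,1]$.

If $s\le n$, form and invert $Z^TZ+\mu I$ and use the Woodbury formula. If $s>n$, form and invert $P$ itself. In either case the setup costs $\tilde O(nds+ns^{\omega-1})$ operations, and each application of $P^{-1}$ costs $O(ns)$. The setup is within the claimed bound because $2\gamma-1\le\gamma$ and
$$(2\gamma-1)(\omega-1)=\frac{(\omega-1)^2}{5-\omega}\le\gamma .$$

*Noisy products.* Let $m=\lceil1900\,N^{1/2}\kappa^{-1/4}\rceil$. Let $H_0,H_1,\dots$ be independent copies of the matrix with entries
$$\sum_\ell c_\ell\,\mathcal H_\eta(\sqrt{\tau_\ell}\,\mathbf x_i,\sqrt{\tau_\ell}\,\mathbf x_j).$$
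Write $H_t=K+E_t+E_t'$, where $K'+E_t$ is the same matrix with $\mathcal H$ in place of $\mathcal H_\eta$. Then $E_t$ has mean zero, and the entries of $E_t'$ are at most $(d+1)\eta$ in absolute value.

Apply Theorem 2.1(b) to each row and each $\ell$, and use convexity of the square and $K'\preceq A$. This gives the first of the following bounds, and $A\succeq\lambda I$ gives the second. For every fixed $\mathbf a$,
$$\mathbf E\|E_t\mathbf a\|_2^2\le\frac{4nd}{m^2}\|\mathbf a\|_A^2,\qquad 
\|E_t'\mathbf a\|_2\le\frac{2nd\eta}{\sqrt\lambda}\|\mathbf a\|_A . \tag{3.6}$$

*Iteration.* We use Polyak's momentum method [27] with $q=1-1/(2\sqrt\kappa)$. Starting from $\mathbf a_{-1}=\mathbf a_0=0$, set
$$\mathbf a_{t+1}=\mathbf a_t+q^2(\mathbf a_t-\mathbf a_{t-1})-P^{-1}\big((H_t+\lambda I)\mathbf a_t-\mathbf r\big).$$
Let $\mathbf a^*=A^{-1}\mathbf r$ and $\mathbf u_t=P^{1/2}(\mathbf a_t-\mathbf a^*)$. Define $C_{-1}=0$, $C_0=I$ and
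$$C_{t+1}=((1+q^2)I-M)C_t-q^2C_{t-1}.$$
By induction,
$$\mathbf u_t=(C_t-q^2C_{t-1})\mathbf u_0-\sum_{k<t}C_{t-1-k}P^{-1/2}(E_k+E_k')\mathbf a_k . \tag{3.7}$$

For an eigenvalue $\sigma$ of $M$, write $1+q^2-\sigma=2q\cos\theta$. Since $(1-q)^2\le\sigma/4$ and $q\ge1/2$,
$$4q^2\sin^2\theta=\big(\sigma-(1-q)^2\big)\big((1+q)^2-\sigma\big)\ge\tfrac{15}{16}\sigma .$$
Thus $\theta$ is real and $\sin^2\theta\ge\sigma/5$. The corresponding eigenvalue of $C_t$ is $q^t\sin((t+1)\theta)/\sin\theta$. Also,
$$|\sin((t+1)\theta)-q\sin(t\theta)|\le|e^{\imath\theta}-q|=\sqrt\sigma .$$
It follows that
$$\|M^{1/2}C_t\|_2\le\sqrt5\,q^t,\qquad\|C_t-q^2C_{t-1}\|_2\le\sqrt5\,q^t . \tag{3.8}$$

*Error analysis.* We may normalize so that $\|\mathbf a^*\|_A=\|\mathbf r\|_{A^{-1}}=1$. Put
$$\Delta_t=(\mathbf E\|\mathbf a_t-\mathbf a^*\|_A^2)^{1/2}=(\mathbf E\|M^{1/2}\mathbf u_t\|_2^2)^{1/2}.$$
Multiply (3.7) by $M^{1/2}$. The terms containing $E_k$ are orthogonal in $L^2$, because $E_k$ has mean zero and is independent of the earlier steps. For the terms containing $E_k'$ we use the triangle inequality.

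We have $\|P^{-1/2}\|_2\le\mu^{-1/2}$ and $\sum_kq^{2k}\le\sum_kq^k=2\sqrt\kappa$. So (3.6) and (3.8) give
$$\Delta_t\le\sqrt5\,q^t+\Big[\Big(\frac{40\sqrt\kappa\,nd}{\mu m^2}\Big)^{1/2}+\frac{4\sqrt{5\kappa}\,nd\,\eta}{\sqrt{\mu\lambda}}\Big]\max_{k<t}(1+\Delta_k).$$
Substituting $\mu=\kappa\lambda/9$, the bracket is at most
$$\frac{19N^{1/2}\kappa^{-1/4}}{m}+27N\eta\le\frac1{50}.$$
Since $\Delta_0=1$, induction gives $\Delta_t\le3$ for all $t$. Hence $\Delta_t\le\sqrt5\,q^t+0.08$. For $t=\lceil6\sqrt\kappa\rceil$ we have $q^t\le e^{-3}$, and so $\Delta_t\le1/4$.

*Operation count.* There are $O(\sqrt\kappa)$ steps, each of cost $\tilde O(ns+ndm^{\omega-1})$. From $\kappa\le9N^{2-2\gamma}$ we get
$$\sqrt\kappa\,s=\tilde O(N^\gamma),\qquad 
\sqrt\kappa\,m^{\omega-1}=O\big(N^{(\omega-1)/2}\kappa^{(3-\omega)/4}\big)=O(N^\gamma).$$
The last step uses $(\omega-1)+(1-\gamma)(3-\omega)=2\gamma$, which follows from (2.1). ∎

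*Proof of Theorem 2.4.* Condition on a successful setup. Let $\epsilon_0=\epsilon/20$ and $\mathbf r_0=\mathbf b$. For $k=0,\dots,T-1$, perform the following steps with fresh randomness.

1. Apply Lemma 3.3 to $\mathbf r_k$, and call the result $\mathbf a^{(k)}$.
2. Apply Theorem 2.2 to $\mathbf a^{(k)}$ with accuracy $\epsilon_0\lambda/n$, and call the result $\mathbf v^{(k)}$.
3. Set $\mathbf r_{k+1}=\mathbf r_k-\mathbf v^{(k)}-\lambda\mathbf a^{(k)}$.

Return $\hat{\mathbf a}=\sum_{k<T}\mathbf a^{(k)}$.

*Contraction.* Let $\rho_k=(\mathbf E\|\mathbf r_k\|_{A^{-1}}^2)^{1/2}$ and $\mathbf g_k=\mathbf v^{(k)}-K\mathbf a^{(k)}$. Every vector satisfies $\|\mathbf a\|_1^2\le n\|\mathbf a\|_A^2/\lambda$. Summing (2.3) over $i$ and using Lemma 3.3, we get
$$\mathbf E\|\mathbf g_k\|_2^2\le\epsilon_0^2\lambda\,\mathbf E\|\mathbf a^{(k)}\|_A^2\le\epsilon_0^2\lambda\,(\tfrac54\rho_k)^2 .$$
Since $\mathbf r_{k+1}=(\mathbf r_k-A\mathbf a^{(k)})-\mathbf g_k$ and $A\succeq\lambda I$,
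$$\rho_{k+1}\le\tfrac14\rho_k+\tfrac54\epsilon_0\rho_k\le\tfrac12\rho_k .$$

*Residual.* We have $\mathbf b-A\hat{\mathbf a}=\mathbf r_T+\sum_{k<T}\mathbf g_k$ and $\|A\|_2\le2n$. Therefore
$$\big(\mathbf E\|\mathbf b-A\hat{\mathbf a}\|_2^2\big)^{1/2}\le\sqrt{2n}\,2^{-T}\rho_0+\tfrac52\epsilon_0\sqrt\lambda\,\rho_0\le\tfrac15\epsilon\sqrt\lambda\,\rho_0$$
for some $T=O(\log(n/(\lambda\epsilon)))$. Here $\rho_0^2=\mathbf b^TA^{-1}\mathbf b$.

By Markov's inequality, (2.4) fails with conditional probability at most $1/25$. The total failure probability is at most $1/25+1/20<1/10$. The cost is that of $T$ calls to Lemma 3.3 and to Theorem 2.2, which is the stated bound.

*Objective.* The function $J$ is minimized at $\mathbf a^*=A^{-1}\mathbf b$, with value $\lambda\mathbf b^TA^{-1}\mathbf b$. Since $K^2+\lambda K\preceq A^2$,
$$J(\hat{\mathbf a})-J(\mathbf a^*)=(\hat{\mathbf a}-\mathbf a^*)^T(K^2+\lambda K)(\hat{\mathbf a}-\mathbf a^*)\le\|A\hat{\mathbf a}-\mathbf b\|_2^2 .$$
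The last claim now follows from (2.4). ∎

## 4 Optimality of the rate and the limits of low rank

The next proposition applies even when the diameter and the bandwidth are fixed, as they are in [1].

**Proposition 4.1.** *Fix an integer $k\ge1$, and let $c=e^{-2}2^{k-1}/k!$. In dimension $d=\lceil4(2n)^{2/k}\ln n\rceil$ there are $n$ unit vectors whose Gaussian kernel matrix satisfies $K_{ij}\ge e^{-4}$ and $K\succeq cI$. For this matrix the following hold.*

*(a) Every matrix $\widetilde K$ of rank at most $r$, where $1\le r\le n/2$, satisfies*
$$\|K-\widetilde K\|_F^2\ge\frac{c^2n}{2},\qquad\max_{i,j}|K_{ij}-\widetilde K_{ij}|\ge\frac{c}{2\sqrt r}.$$

*(b) If $\mathbf w$ is the all-ones vector and $\mathbf w'$ has at most $n/2$ nonzero entries, then*
$$\|K\mathbf w-K\mathbf w'\|_2\ge c\|\mathbf w\|_2/\sqrt2 .$$

*Proof.* Draw the points uniformly from $\{\pm d^{-1/2}\}^d$. By Hoeffding's inequality, a given pair has $|\mathbf x_i^T\mathbf x_j|>(2n)^{-1/k}$ with probability at most $2/n^2$. Some choice of points therefore has no such pair.

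Let $G$ be the Gram matrix of these points. Diagonal dominance gives $G^{\circ k}\succeq I/2$. All entrywise powers of $G$ are positive semidefinite, so
$$K=e^{-2}\sum_{l\ge0}\frac{2^l}{l!}G^{\circ l}\succeq cI .$$
This gives (b). It also gives the first bound in (a), by the Eckart–Young theorem.

For the second bound, restrict to a $2r\times2r$ principal submatrix. The squared error on its $4r^2$ entries is at least $rc^2$. ∎

For a random sign vector $\mathbf w$, the mean of $\|(K-\widetilde K)\mathbf w\|_2^2$ is $\|K-\widetilde K\|_F^2$. So for a small fixed $\epsilon$, no approximation of rank $n/2$ chosen independently of $\mathbf w$ has root-mean-square error $\epsilon\|\mathbf w\|_2$ on all inputs. No weighted subset of half the sources attains this error either. The effective dimension at $\lambda=1$ is at least $cn/(1+c)$. Yet with $k=20$, both Corollary 2.3(b) and Theorem 2.4 use $O(n^{1.94})$ operations on these points, for fixed $\epsilon$ and $\lambda$.

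The proposition also shows that the rate in Theorem 2.1(c) is optimal for its format. A sum of $Q$ entrywise products of two rank-$m$ matrices has rank at most $Qm^2$. If $Qm^2\le n/2$, its maximum error is therefore at least $c/(2m\sqrt Q)$. On the unit sphere, $\mathcal H_\eta$ is such a sum with $Q=\tilde O(d)$. Its error $\tilde O(\sqrt d/m)$ thus has the best possible dependence on $m$.

## 5 Conclusions

Subquadratic computation with RBF kernel matrices does not require a low numerical rank. Entrywise products of low-rank kernels, combined so that their first-order errors cancel, can be applied quickly for every point set and bandwidth. They yield kernel sums in $\tilde O(nd\,\epsilon^{-0.814})$ operations. For $d=n^{o(1)}$ and fixed accuracy and regularization, they yield matrix-vector products and ridge regression in $O(n^{1.814})$ operations.

These are asymptotic operation counts in real arithmetic. They depend on fast matrix multiplication, and we make no claim of practical speed.

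Two questions remain open. We do not know whether the exponent of $1/\epsilon$ can go below $2/3$. We also do not know whether every inverse-polynomial accuracy is attainable in truly subquadratic time when $d=n^{o(1)}$.
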